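\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Qch}{\mathsf{Qch}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\bbb}{\mathcal{B}}
\newcommand{\eee}{\mathcal{E}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\nnn}{\mathcal{N}}
\newcommand{\qqq}{\mathcal{Q}}
\newcommand{\yyy}{\mathcal{Y}}
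\newcommand{\zzz}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}

\title[Cyclotomic deformation rings]{Cyclotomic deformation rings for categories of sheaves on non-liftable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every prime power $q=p^r>2$, we construct a smooth projective variety $X$ over $\FF_p$ whose versal deformation ring is $\FF_p$, whereas the versal deformation ring of the abelian category $\Qch(X)$ is $\ZZ_p[\zeta_q]$. So $X$ lifts to no ring in which $p\neq0$, and its category of sheaves lifts exactly to the rings containing a root of the $q$-th cyclotomic polynomial. The same method gives noncommutative lifts to characteristic zero of many known non-liftable varieties, among them Totaro's Fano varieties violating Kodaira vanishing. For these Fano varieties we determine the least possible ramification of a lift.
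\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over a perfect field $k$ of characteristic $p>0$, and let $W$ be the ring of Witt vectors of $k$. Besides deforming the scheme $X$, one can deform the abelian category $\Qch(X)$ in the sense of Lowen and Van den Bergh \cite{LVdB1}. The second theory is governed by Hochschild cohomology \cite{LVdB2}, and Lowen's local to global spectral sequence \cite{Lsheaf}
$$E_2^{i,j}=H^i(X,\wedge^jT_X)\Rightarrow HH^{i+j}(X)$$
compares it with the first. The row $j=1$ contains the classical deformations and obstructions, and $H^0(X,\wedge^2T_X)$ accounts for the noncommutative directions.

In characteristic zero, the formality theorem separates these contributions. If $H^1(X,\ooo_X)=H^2(X,\ooo_X)=0$, a deformation of $\Qch(X)$ amounts to a deformation of the scheme together with a Poisson bracket on it \cite{Kontsevich,Yekutieli}. In mixed characteristic the basic question is whether $X$ lifts at all, and one would like to know whether the noncommutative directions can remove the obstruction. The available results point the other way. Moore \cite{Moore} proves that for $p\neq2$, a lift of $X$ extends along a square-zero extension if and only if its derived category does. He also proves that the two deformation problems agree when $H^1(X,\ooo_X)$, $H^2(X,\ooo_X)$ and $H^0(X,\wedge^2T_X)$ vanish.

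We show that a single bivector can remove the obstruction to all orders, and that it does so at a root of unity. Let $q=p^r>2$, let $\Phi_q$ be the $q$-th cyclotomic polynomial and let $\zeta$ be a root of $\Phi_q$. We construct a smooth projective rational sixfold $X$ with the following properties (Theorem \ref{main}):
\begin{enumerate}
\item The versal deformation ring of the scheme $X$ is $k$.
\item The versal deformation ring of the category $\Qch(X)$ is $W[\zeta]$.
\end{enumerate}
Thus $X$ is rigid and has no lift to a ring in which $p\neq0$, while \emph{$\Qch(X)$ lifts to an artinian local ring with residue field $k$ if and only if this ring contains a root of $\Phi_q$}. The versal lift is algebraic: it is the category of modules over a coherent sheaf of algebras on a smooth projective $W[\zeta]$-scheme. The proof is elementary.

The construction rests on lifting the algebra $F_*\ooo_Y$, for the $q$-th power Frobenius $F$ of a variety $Y$, to a sheaf of noncommutative algebras (Definition \ref{qF}). Once this is done, the Frobenius pullback of any liftable family over $Y$ has a noncommutative lift. Many of the known non-liftable varieties are such pullbacks with $Y$ a flag variety. For odd $p$ (with $p>3$ in type $G_2$) we obtain noncommutative lifts to $W[\zeta]$ of the homogeneous varieties $G/(P\cap G_rP')$ with non-reduced stabilizer, including those of Lauritzen and Rao \cite{LR}, and of the blown-up Frobenius graphs of Achinger and Zdanowicz \cite{AZ} (Theorem \ref{homog}).

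For one family we work in every characteristic and find the optimal ramification. Let $X_n=\PP(F^*\qqq)$, where $\qqq$ is the tautological bundle of rank two on $\Gr(2,n)$ and $n\geq4$. This variety is Fano for $n>q$, and Totaro's counterexamples to Kodaira vanishing \cite{Totaro} are of this form. It has no commutative lift to a ring in which $p\neq 0$, as Zdanowicz \cite{Zdanowicz} proved for $q=p$. We show (Theorem \ref{bound}):
\begin{enumerate}
\setcounter{enumi}{2}
\item $\Qch(X_n)$ lifts to $W[\zeta]$.
\item If $\Qch(X_n)$ lifts to an artinian local ring $(\Lambda,\mm)$, then $p\in\mm^{q-q/p}$.
\end{enumerate}
So the least ramification index of a lift of $\Qch(X_n)$ to a discrete valuation ring of characteristic zero is exactly $p^{r-1}(p-1)$.

Several of our ingredients come from earlier work. The idea that Frobenius survives in characteristic zero after quantization is due to Lusztig \cite{Lroots}. It was used geometrically by Kumar and Littelmann \cite{KL}, and over $\mathbb{C}$ the resulting sheaf of algebras on a flag variety appears in the work of Tanisaki \cite{Tanisaki}. Kaledin \cite[Remark 2.8]{Kaledin} discusses such quantum Frobenius maps for other Poisson varieties. Propositions \ref{flag} and \ref{grass} are integral versions of known constructions. The threefold of \S\ref{threefold} is a blow-up of the kind used by Gross, Hacking and Keel \cite{GHK} to describe cluster varieties, and the identity behind \S\ref{sheafA} is the one behind the quantum Frobenius map of Fock and Goncharov \cite{FG}. Blowing up the graph of Frobenius to destroy liftability is the device of \cite{AZ}. What is new here is the use of these tools to lift non-liftable varieties, the determination of the deformation ring in (2), and the bound (4).

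Finally, let us indicate the limits of these results. We do not treat all homogeneous varieties with non-reduced stabilizer, almost none of which lift modulo $p^2$ by a theorem of Sotto \cite{Sotto}. Nor do we address Lieblich's question whether liftability is a derived invariant (see \cite{Moore}): our lifts are noncommutative, and we do not construct Fourier--Mukai partners.

\section{Lifts of the structure sheaf}
\subsection{The two deformation rings of a variety}
We fix a perfect field $k$ of characteristic $p$ and a power $q=p^r$ with $r\geq1$. We put
$$\varphi=q-q/p,\qquad S=W[\zeta]=W[t]/(\Phi_q(t)),\qquad h=\zeta-1,\qquad W_2=W/p^2.$$
The ring $S$ is a discrete valuation ring with uniformizer $h$, and $pS=h^{\varphi}S$. All our varieties are defined over $\FF_p$, and $F$ denotes the $k$-morphism obtained by base change from the $q$-th power Frobenius. The letter $\Lambda$ stands for a commutative artinian local $W$-algebra with maximal ideal $\mm$ and residue field $k$.

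Let $X$ be a smooth projective variety over $k$. A \emph{lift} of $X$ to $\Lambda$ is a sheaf $\aaa$ of flat associative $\Lambda$-algebras on $X$, with an isomorphism $\aaa\otimes_\Lambda k\cong\ooo_X$. The \emph{commutative lifts} are the usual flat deformations of the scheme $X$. A lift to $S$ is a compatible system of lifts to the rings $S/h^n$. For the varieties in this paper, lifts are the same as deformations of $\Qch(X)$, by the following consequence of Lowen's work.

\begin{proposition}\label{compare}
If $H^1(X,\ooo_X)=H^2(X,\ooo_X)=0$, then isomorphism classes of lifts of $X$ to $\Lambda$ correspond bijectively to equivalence classes of flat abelian $\Lambda$-deformations of $\Qch(X)$.
\end{proposition}
\begin{proof}
By \cite[Theorems 1.2 and 1.4]{Lalg}, the flat deformations of $\Qch(X)$, of $\Mod(\ooo_X)$, and of $\ooo_X$ as an algebroid prestack correspond to each other. The algebroid attached to a deformation consists of the flat lifts of the objects $\ooo_U$. By \cite{Lobs}, along a small extension the obstruction to lifting the object $\ooo_X$ lies in $H^2(X,\ooo_X)$, and its lifts form a torsor under $H^1(X,\ooo_X)$. So $\ooo_X$ has a flat lift which is unique up to isomorphism. Taking its sheaf of endomorphisms is inverse to $\aaa\mapsto\Mod(\aaa)$.
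\end{proof}

Suppose $\mm^2=0$. The commutator of a lift $\aaa$ then induces an alternating biderivation $\ooo_X\times\ooo_X\to\mm\otimes_k\ooo_X$, that is, an element
$$\pi(\aaa)\in\mm\otimes_kH^0(X,\wedge^2T_X).$$
It is compatible with base change, and it vanishes if and only if $\aaa$ is commutative.

The functor of isomorphism classes of lifts satisfies Schlessinger's conditions (H1) and (H2). Indeed, the verification for schemes in \cite[\S3]{Schlessinger} takes fibre products of sheaves of flat algebras and does not use their commutativity. The tangent space $t^{\nc}_X$ of the functor lies in an exact sequence
\begin{equation}\label{tangent}
0\lra H^1(X,T_X)\lra t^{\nc}_X\xrightarrow{\ \pi\ }H^0(X,\wedge^2T_X),
\end{equation}
so it is finite dimensional. Hence the functor has a hull $R^{\nc}_X$. In the situation of Proposition \ref{compare} we call it the \emph{versal deformation ring of $\Qch(X)$}. We write $R_X$ for the hull of the functor of commutative lifts.

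\subsection{A criterion for $R^{\nc}_X=S$}
When the tangent space is a line, one lift to $S$ is enough to determine the ring.

\begin{proposition}\label{criterion}
Let $q>2$. Suppose that
\begin{enumerate}
\item $H^1(X,T_X)=0$ and $\dim H^0(X,\wedge^2T_X)\leq1$;
\item $X$ has no commutative lift to $W_2$;
\item $X$ has a lift to $S$ which is not commutative modulo $h^2$.
\end{enumerate}
Then $R_X=k$, and the lift in (3) induces an isomorphism $R^{\nc}_X\cong S$.
\end{proposition}
\begin{proof}
By (1), $R_X$ is a quotient of $W$, and by (2) it equals $k$.

Since $\varphi\geq2$, we have $S/h^2=k[\varepsilon]$. By (\ref{tangent}), (1) and (3), the space $t^{\nc}_X$ is a line, spanned by the reduction of the given lift. So this lift is induced by a surjection $R^{\nc}_X\to S$. Choosing a preimage $t$ of $h$, we obtain
$$R^{\nc}_X=W[[t]]/I,\qquad I=\Phi_q(1+t)\,J$$
for some ideal $J$. We have to show that $J$ is the unit ideal.

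If it is not, then $I\subset(p,t)^2$, and the versal lift induces a lift $\aaa$ to $W[t]/(p,t)^2$. Write $\pi(\aaa)=(\alpha t+\beta p)\otimes\pi_0$, where $\pi_0$ spans $H^0(X,\wedge^2T_X)$ and $\alpha,\beta\in k$. By (3) we have $\alpha\neq0$. The base change of $\aaa$ along $t\mapsto-(\beta/\alpha)p$ is a commutative lift to $W_2$, contrary to (2).
\end{proof}

\subsection{Quantum Frobenius structures}
All our lifts arise from the following datum.

\begin{definition}\label{qF}
A \emph{quantum Frobenius structure} on a smooth projective variety $Y$ is a pair $(\yyy,\aaa)$. Here $\yyy$ is a smooth projective $S$-scheme with special fibre $Y$, and $\aaa$ is a coherent $\ooo_\yyy$-algebra, flat over $S$ and with $\ooo_{\yyy}$ central, together with an isomorphism of $\ooo_Y$-algebras $\aaa/h\aaa\cong F_*\ooo_Y$.
\end{definition}

\begin{proposition}\label{pullback}
Let $(\yyy,\aaa)$ be a quantum Frobenius structure on $Y$. Let $g:\zzz\to\yyy$ be smooth, projective and surjective, with special fibre $Z\to Y$. Then $X=Z\times_{Y,F}Y$ is smooth and projective, and $g^*\aaa$ defines a lift of $X$ to $S$. If $\aaa$ is not commutative modulo $h^2$, then neither is this lift.
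\end{proposition}
\begin{proof}
The projection $X\to Y$ is smooth and projective. The other projection $\nu:X\to Z$ is a finite homeomorphism, and $g^*\aaa/h\,g^*\aaa\cong\nu_*\ooo_X$. As $g$ is flat, $g^*\aaa$ is flat over $S$. Identifying the spaces $X$ and $Z$, we see that the sheaves $g^*\aaa/h^ng^*\aaa$ are lifts of $X$. The last claim holds because $g$ is faithfully flat.
\end{proof}

Such a lift is algebraic: the category of quasi-coherent $g^*\aaa$-modules on $\zzz$ is defined over $S$ itself, and the objects killed by $h$ form $\Qch(X)$.

\section{A cyclotomic deformation ring}
We shall use two standard facts about the blow-up $\sigma:V'\to V$ of a smooth variety along a smooth centre $C$ of codimension at least two. First, $\sigma_*T_{V'}$ is the sheaf of vector fields tangent to $C$, and the higher direct images vanish. This gives an exact sequence
\begin{equation}\label{blowup}
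H^0(V,T_V)\lra H^0(C,\nnn_C)\lra H^1(V',T_{V'})\lra H^1(V,T_V).
\end{equation}
Secondly, a bivector $\pi$ on $V'$ extends from $V\setminus C$ to $V$. For a local function $f$ on $V$, the field $\pi(df,-)$ is a section of $\sigma_*T_{V'}$. Hence
\begin{equation}\label{tang}
\pi(df,-)\ \text{is tangent to $C$ for all $f\in\ooo_V$.}
\end{equation}

\subsection{The threefold $Y$}\label{threefold}
Let $Y_0$ be obtained from $\PP^3$ by blowing up the four coordinate points, and then the strict transforms of the six coordinate lines. This is the toric variety with lattices
$$N=\ZZ^4/\ZZ(1,1,1,1),\qquad M=\{m\in\ZZ^4\mid\text{the coordinates of $m$ have sum $0$}\},$$
whose rays are spanned by the vectors $e_I=\sum_{i\in I}e_i$ for $\varnothing\neq I\subsetneq\{1,2,3,4\}$, and whose cones correspond to chains of subsets. We write $D_I$ for the boundary divisors, $\chi^m$ for the characters, and $\ttt=N\otimes k$ for the invariant vector fields. Put
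$$v_1=e_{\{1,2\}},\quad m_1=(1,-1,0,0),\qquad v_2=e_{\{2,3\}},\quad m_2=(0,1,-1,0).$$
Then
\begin{equation}\label{pairing}
\langle m_1,v_1\rangle=\langle m_2,v_2\rangle=0,\qquad\langle m_1,v_2\rangle=-1,\qquad\langle m_2,v_1\rangle=1.
\end{equation}
The divisor with ray $v_i$ is $\PP^1\times\PP^1$, with normal bundle $\ooo(-1,-1)$, and $\chi^{m_i}$ is the coordinate on one factor. Let $C_i$ be the curve $\chi^{m_i}=1$ on this divisor. The two divisors are disjoint. We let
$$b:Y\lra Y_0$$
be the blow-up of $C_1\cup C_2$. The whole construction makes sense over $\ZZ$.

\begin{proposition}\label{Y}
\begin{enumerate}
\item $H^1(Y,T_Y)=0$.
\item $H^0(Y,F^*b^*T_{Y_0})=F^*\ttt$ and $H^0(Y,T_Y)\subset\ttt$. The pullback map $H^0(Y,T_Y)\to H^0(Y,F^*T_Y)$ is bijective.
\item $H^0(Y,\wedge^2T_Y)\subset k\,v_1\wedge v_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We apply (\ref{blowup}) three times. Vector fields on $\PP^3$ take arbitrary values at the four points. The six strict transforms have normal bundle $\ooo(-1)^2$, which has no sections. Finally, $\nnn_{C_i}$ has a trivial subbundle with quotient $\ooo(-1)$, so $H^0(\nnn_{C_i})=k$, and $\xi\in\ttt$ maps to $\langle m_i,\xi\rangle$. By (\ref{pairing}), the map $\ttt\to H^0(\nnn_{C_1})\oplus H^0(\nnn_{C_2})$ is onto.

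(2) A non-zero $m\in M$ has a positive coordinate $i$ and a negative coordinate $j$. It is negative on $e_I$ both for $I=\{j\}$ and for $I$ the complement of $\{i\}$. Hence $H^0(Y_0,\ooo(aD_I))=k$ for all $I$ and all $a\geq0$. The Euler sequence
$$0\lra\ooo^{11}\lra\bigoplus_I\ooo(D_I)\lra T_{Y_0}\lra0$$
and its pullback under $F$ now give $H^0(T_{Y_0})=\ttt$ and $H^0(F^*T_{Y_0})=F^*\ttt$. Since $b_*\ooo_Y=\ooo_{Y_0}$ and $T_Y\subset b^*T_{Y_0}$, the first two claims follow. As $F$ is faithfully flat, a section $F^*\xi$ lies in $F^*T_Y$ if and only if $\xi$ lies in $T_Y$. This proves the third.

(3) We first show that $H^0(\wedge^2T_{Y_0})=\wedge^2\ttt$. This space is spanned by sections $\chi^m\omega$ with $0\neq\omega\in\wedge^2\ttt$. Such a section is regular along $D_I$ only if $\langle m,e_I\rangle\geq0$, or $\langle m,e_I\rangle=-1$ and $\omega\wedge e_I=0$. Suppose $m\neq0$. Taking for $I$ the set of negative coordinates, we see that $m$ has one coordinate $j$ equal to $-1$, one equal to $1$, and two coordinates $a,a'$ equal to $0$. So $\omega\wedge e_I=0$ for $I=\{j\},\{j,a\},\{j,a'\}$. These three vectors form a basis of $N$, which forces $\omega=0$.

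Thus a bivector on $Y$ is an element $\omega\in\wedge^2\ttt$. By (\ref{tang}), the contraction $\iota_{m_i}\omega\in\ttt$ vanishes along $C_i$. As $C_i$ meets the open orbit of the divisor with ray $v_i$, this means that $\iota_{m_i}\omega\in k\,v_i$. In the basis $v_1,v_2,e_4$ of $N$, write
$$\omega=\alpha\,v_1\wedge v_2+\beta\,v_1\wedge e_4+\gamma\,v_2\wedge e_4.$$
Then $\iota_{m_1}\omega=\alpha v_1-\gamma e_4$ and $\iota_{m_2}\omega=\alpha v_2+\beta e_4$, so $\beta=\gamma=0$.
\end{proof}

\subsection{The sheaf $\aaa$ lifting $F_*\ooo_Y$}\label{sheafA}
Let $b:\yyy\to\yyy_0$ be the same blow-up over $S$.

\begin{proposition}\label{A}
There is a quantum Frobenius structure $(\yyy,\aaa)$ on $Y$, and $\aaa$ is not commutative modulo $h^2$.
\end{proposition}
\begin{proof}
Let $\TT$ be the quantum torus with $S$-basis $(x^m)_{m\in M}$ and product
$$x^mx^{m'}=\zeta^{\langle m,v_1\rangle\langle m',v_2\rangle}x^{m+m'}.$$
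We embed $S[M]$ in its centre by $\chi^m\mapsto x^{qm}$. Modulo $h$, this embedding is $F^*:k[M]\to k[M]$. We have $(x^m)^q=\pm x^{qm}$ for all $m$, and (\ref{pairing}) gives
\begin{equation}\label{comm}
(x^{m_i})^q=x^{qm_i},\qquad x^{m_i}x^m=\zeta^{\langle m,v_i\rangle}x^mx^{m_i}.
\end{equation}
Let $\KK_0$ and $\KK$ be the localizations of $\TT$ at the primes $(h)$ and $(0)$ of $S[M]$. Then $\KK$ is a finite dimensional algebra over the function field of $\yyy$, and $\KK_0/h\KK_0=k(Y)$. We construct $\aaa$ inside the constant sheaf $\KK$, so that gluing only requires equality on overlaps.

For a cone $\tau$, let $U_\tau\subset\yyy_0$ be its chart. The algebras $\bigoplus_{m\in\tau^\vee\cap M}Sx^m$ form a coherent algebra $\aaa_0$ on $\yyy_0$ which reduces to $F_*\ooo_{Y_0}$. Away from the exceptional divisors of $b$ we put $\aaa=\aaa_0$.

Now let $v_i=e_I$ with $i\in\{1,2\}$. The centre $C_i$ is covered by the two charts $U_\tau$, where $\tau$ is spanned by $v_i$ and $e_J$, and $J\supset I$ has three elements. These charts do not meet the other centre. Fix one of them. The vector $m_i$ generates $\tau^\perp\cap M$. Complete it to a basis $m_i,m',m''$ of $M$ with $m',m''$ dual to $v_i,e_J$, and put
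$$u=x^{m_i},\qquad x=x^{m'},\qquad z=x^{m''},\qquad y=x^{-1}(u-1).$$
Then $U_\tau=\Spec S[x^q,z^q,u^{\pm q}]$, and the centre has ideal $(x^q,u^q-1)$. By (\ref{comm}) we have $uz=zu$ and $ux=\zeta xu$, whence
$$y^q=x^{-q}\prod_{j=0}^{q-1}(\zeta^{-j}u-1)=(-1)^{q-1}x^{-q}(u^q-1).$$
So $y$ is a unit of $\KK_0$, and $b^{-1}(U_\tau)$ is covered by
$$V'=\Spec S[x^q,y^q,z^q,u^{\pm q}],\qquad V''=\Spec S[y^{-q},z^q,u^{\pm q}].$$
Let $L=S[z,u^{\pm1}]$. Conjugation by $x$ or $y$ preserves $L$, and $xy=u-1$ and $yx=\zeta u-1$ belong to $L$. Therefore
$$A'=\bigoplus_{j>0}x^jL\oplus\bigoplus_{j\geq0}y^jL,\qquad A''=\bigoplus_{j\leq0}y^jL$$
are subalgebras of $\KK_0$. They are finite over $\ooo(V')$ and $\ooo(V'')$ respectively, and we let them define $\aaa$ on $V'$ and $V''$. Their monomial $S$-bases reduce in $k(Y)$ to bases of
\begin{equation}\label{charts}
k[x,y,z,u^{\pm1}]/(xy-u+1)\qquad\text{and}\qquad k[y^{-1},z,u^{\pm1}],
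\end{equation}
which are the coordinate rings of the corresponding charts of $Y$.

We check the overlaps. On $V'\cap V''$ both algebras become $\bigoplus_{j\in\ZZ}y^jL$, because $x=(u-1)y^{-1}$. The complement of the exceptional divisor in $b^{-1}(U_\tau)$ is covered by the open sets $\{x^q\neq0\}\subset V'$ and $\{u^q\neq1\}\subset V''$. On the first $x$ is invertible, and on the second $u-1$ is. In both cases our algebra is generated by $x$ and $L$ over the structure sheaf, so it equals $\aaa_0$. Finally, over the intersection of the two charts $U_\tau$ belonging to $v_i$, the element $z$ is invertible. For both charts, $L$ then becomes the span of the $x^m$ with $\langle m,v_i\rangle=0$. The two elements $x$ differ by a unit of this ring, and so do the two elements $y$. Hence the algebras agree.

We obtain a coherent $S$-flat algebra $\aaa$, and the map $\KK_0\to k(Y)$ identifies $\aaa/h\aaa$ with $F_*\ooo_Y$. Since $ux-xu=hxu$, it is not commutative modulo $h^2$.
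\end{proof}

\subsection{The sixfold $X$}
Let $\Gamma\subset Y\times Y$ be the graph of $F$, and let
$$\sigma:X\lra Y\times Y$$
be its blow-up. This is a smooth projective rational sixfold with $H^i(X,\ooo_X)=0$ for $i>0$.

\begin{proposition}\label{X}
\begin{enumerate}
\item $H^1(X,T_X)=0$ and $\dim H^0(X,\wedge^2T_X)\leq1$.
\item $X$ has no commutative lift to $W_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Along $\Gamma\cong Y$ we have $T_{Y\times Y}=T_Y\oplus F^*T_Y$. Since $dF=0$, the first summand is $T_\Gamma$, and $\nnn_\Gamma=F^*T_Y$. By Proposition \ref{Y} we have $H^1(T_{Y\times Y})=0$, and the vector fields on the second factor map onto $H^0(\nnn_\Gamma)$. So $H^1(X,T_X)=0$ by (\ref{blowup}).

A bivector on $X$ gives a bivector $\pi_1+\pi_{12}+\pi_2$ on $Y\times Y$, where $\pi_1,\pi_2\in H^0(\wedge^2T_Y)$ live on the two factors and $\pi_{12}\in H^0(T_Y)\otimes H^0(T_Y)$. By (\ref{tang}), $\pi_{12}$ and $\pi_2$ vanish along $\Gamma$. By Proposition \ref{Y} they are translation invariant on the product of the open tori, which meets $\Gamma$. So they are zero, and $\pi_1$ is a multiple of $v_1\wedge v_2$.

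(2) Suppose $\widetilde X$ is a commutative lift to $W_2$. We first produce a lift of $F$, as in \cite{AZ}. The exceptional divisor $E$ lifts to a flat divisor $\widetilde E$, because $H^1(E,\ooo_E(E))=0$. The sheaves $\ooo_X$ and $\ooo_E$ have no higher direct images under $\sigma$. Hence $\sigma_*\ooo_{\widetilde X}\to\sigma_*\ooo_{\widetilde E}$ is a map of flat sheaves which lifts $\ooo_{Y\times Y}\to\ooo_\Gamma$, and it is therefore surjective. Let $\widetilde Y\to\widetilde Y_0$ be the standard model of $b$ over $W_2$. Since $H^1(T_{Y\times Y})=0$, our lift of $Y\times Y$ is $\widetilde Y\times\widetilde Y$. The lift of $\Gamma$ projects isomorphically onto the first factor, so it is the graph of a morphism $\widetilde F:\widetilde Y\to\widetilde Y$ lifting $F$.

The morphisms $\widetilde Y\to\widetilde Y_0$ lifting $bF$ form a torsor under $H^0(F^*b^*T_{Y_0})=F^*\ttt$. So any two differ by a translation by a point of the torus. One of them is given by $\chi^m\mapsto\chi^{qm}$. It follows that $\widetilde F^*\chi^m\in W_2^\times\chi^{qm}$ for all $m$.

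Consider the first chart in (\ref{charts}), which is preserved by $\widetilde F$. Its ring over $W_2$ is $W_2[x,y,z,u^{-1}]$ with $u=1+xy$, and $x$ and $u$ are characters. Applying $\widetilde F^*$ to $u-1=xy$, we find a unit $c\in W_2$ such that
$$c(1+xy)^q-1=0\quad\text{in }W_2[x,y,z]/(x^q).$$
But the coefficient of $(xy)^{q/p}$ is $c\binom{q}{q/p}$, which is $p$ times a unit. This is a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $q>2$. The versal deformation ring of the scheme $X$ is $k$, and that of the abelian category $\Qch(X)$ is $W[\zeta]$. In particular, $\Qch(X)$ has a flat deformation over $\Lambda$ if and only if $\Phi_q$ has a root in $\Lambda$. The versal deformation comes from a coherent sheaf of algebras on a smooth projective $W[\zeta]$-scheme.
\end{theorem}
\begin{proof}
Let $\zzz$ be the blow-up of the diagonal in $\yyy\times_S\yyy$. The first projection $\zzz\to\yyy$ is smooth, projective and surjective. The inverse image of the diagonal under the flat morphism $F\times1$ is $\Gamma$, so $Z\times_{Y,F}Y=X$. By Propositions \ref{pullback} and \ref{A}, $X$ has a lift to $S$ which is not commutative modulo $h^2$. By Proposition \ref{X}, the other hypotheses of Proposition \ref{criterion} hold as well. We conclude by Proposition \ref{compare}.
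\end{proof}

\section{Lifts of homogeneous varieties}
\subsection{Graded algebras}
For flag varieties it is convenient to work with homogeneous coordinates. Let $\yyy$ be a smooth projective $S$-scheme with special fibre $Y$. Let $\LLL$ be an ample line bundle on $\yyy$ whose restriction $L$ to $Y$ is defined over $\FF_p$. Suppose that $A_S=\bigoplus_{n\geq0}H^0(\yyy,\LLL^n)$ reduces to $A=\bigoplus_{n\geq0}H^0(Y,L^n)$.

\begin{proposition}\label{graded}
Let $B$ be a graded $S$-algebra with finite free components and $B/hB=A$. Let $\psi:A_S\to B$ be a homomorphism with central image which multiplies degrees by $q$ and reduces to $F^*$. Then the $A_S$-algebra $\bigoplus_nB_{qn}$ defines a quantum Frobenius structure on $Y$.
\end{proposition}
\begin{proof}
This algebra is flat over $S$, and it reduces to $\bigoplus_{n\geq0}H^0(Y,F_*\ooo_Y\otimes L^n)$. The latter is a finite $A$-module with associated sheaf $F_*\ooo_Y$. Homogeneous lifts of its generators generate $\bigoplus_nB_{qn}$, by Nakayama's lemma in each degree.
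\end{proof}

\subsection{The flag variety $G/P$}
Let $G$ be a split simply connected semisimple group. In this subsection $p$ is odd, and $p>3$ if $G$ has a factor of type $G_2$. We consider finite free $S$-modules which are graded by the weight lattice and carry an action of Lusztig's quantum group with divided powers $e_i^{(a)},f_i^{(a)}$ at the parameter $\zeta$. We use the following facts \cite[3.1.5, Chapter 31, Theorem 35.1.9]{Lbook}, \cite[\S8]{Lroots}, \cite[Chapter H]{Jantzen}.
\begin{enumerate}
\item[(a)] Tensor products are defined by
$$\Delta e_i^{(n)}=\sum_{a+b=n}\zeta_i^{ab}e_i^{(a)}K_i^b\otimes e_i^{(b)},\qquad\Delta f_i^{(n)}=\sum_{a+b=n}\zeta_i^{-ab}f_i^{(a)}\otimes K_i^{-a}f_i^{(b)}.$$
Here $\zeta_i$ is a power of $\zeta$, and $K_i$ acts in weight $\mu$ by $\zeta_i^{\langle\mu,\alpha_i^\vee\rangle}$. Reduction modulo $h$ is a tensor functor to representations of $G_k$.
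\item[(b)] For dominant $\mu$ there is a Weyl module $V(\mu)$, generated by a vector $\eta$ of weight $\mu$, which reduces to the Weyl module of $G_k$. If a vector of weight $\mu$ in a module is killed by $e_i^{(a)}$ for $a>0$ and by $f_i^{(a)}$ for $a>\langle\mu,\alpha_i^\vee\rangle$, then it is the image of $\eta$ under a unique morphism.
\item[(c)] A representation $U$ of $G_S$ gives a module $U^{\Fr}$ with the same underlying $S$-module. The weights are multiplied by $q$. The operators $e_i^{(a)},f_i^{(a)}$ act as the classical divided powers of order $a/q$ if $q$ divides $a$, and as zero otherwise.
\end{enumerate}
The reduction of $U^{\Fr}$ is the twist of $U/hU$ by $F:G\to G$. In the formulas (a), all powers of $\zeta$ are trivial on the terms which act non-trivially on a tensor product with a factor $U^{\Fr}$. Consequently $(U\otimes U')^{\Fr}=U^{\Fr}\otimes U'^{\Fr}$, and for every module $V$ the flip
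\begin{equation}\label{flip}
U^{\Fr}\otimes V\lra V\otimes U^{\Fr}
\end{equation}
is a morphism.

\begin{proposition}\label{flag}
For every standard parabolic subgroup $P$, the variety $G/P$ has a quantum Frobenius structure with $\yyy=(G/P)_S$.
\end{proposition}
\begin{proof}
Let $U(\mu)$ denote the Weyl modules of $G_S$. Choose a dominant weight $\lambda$ which defines an ample line bundle on $G/P$. Then $A_S=\bigoplus_nU(n\lambda)^*$, where a linear form $\xi$ corresponds to the function $g\mapsto\xi(g\eta)$. The product is dual to the maps
$$U((n+n')\lambda)\lra U(n\lambda)\otimes U(n'\lambda),\qquad\eta\longmapsto\eta\otimes\eta,$$
and $A_S$ reduces to $A$ \cite[II.8]{Jantzen}.

Using (b), we define a product on $B=\bigoplus_nV(n\lambda)^*$ in the same way. It is associative by the uniqueness in (b), and $B/hB=A$. Let $\psi$ be dual to the morphisms $V(qn\lambda)\to U(n\lambda)^{\Fr}$ with $\eta\mapsto\eta$. It is multiplicative, again by uniqueness. Its reduction sends $g\mapsto\xi(g\eta)$ to $g\mapsto\xi(F(g)\eta)$, so it equals $F^*$.

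Left and right multiplication by $\psi(A_S)$ on $B$ are dual to morphisms from $V((qn+n')\lambda)$ to $U(n\lambda)^{\Fr}\otimes V(n'\lambda)$ and to $V(n'\lambda)\otimes U(n\lambda)^{\Fr}$. Both send $\eta$ to $\eta\otimes\eta$, so they correspond under (\ref{flip}). Thus $\psi$ has central image, and Proposition \ref{graded} applies.
\end{proof}

\subsection{The Grassmannian $\Gr(2,n)$}
To include $p=2$ we give a direct argument, using two rows of the quantum matrices of Dipper and Donkin \cite{DD}.

\begin{proposition}\label{grass}
For every $p$, the variety $\Gr(2,n)$ has a quantum Frobenius structure with $\yyy=\Gr(2,n)_S$.
\end{proposition}
\begin{proof}
Let $\MM$ be the $\ZZ[t^{\pm1}]$-algebra generated by commuting elements $a_1,\dots,a_n$ and commuting elements $b_1,\dots,b_n$, subject to
$$b_ia_j=t\,a_jb_i\quad(i\leq j),\qquad b_ja_i=a_ib_j+(t-1)a_jb_i\quad(i<j).$$
The monomials $a^\alpha b^\beta$ form a basis \cite[\S1.1]{DD}. For $i<j$ put $d_{ij}=a_ib_j-a_jb_i$. The Pl\"ucker rings $A_S$ and $A$ are generated by the $d_{ij}$ at $t=1$. Let $B$ be the $S$-algebra they generate at $t=\zeta$, with the $d_{ij}$ in degree one.

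Reduction modulo $h$ maps the free module $B_m$ onto $A_m$. To see that $B/hB=A$, we bound its rank. Let $\kappa$ be the automorphism of $\MM$ with $\kappa(a_i)=t^{-1}a_i$ and $\kappa(b_i)=b_i$. The rules
$$\partial a_i=0,\qquad\partial b_i=a_i,\qquad\partial(xy)=\partial(x)y+\kappa(x)\partial(y)$$
respect the relations, and $\partial d_{ij}=0$. So all products of $m$ elements $d_{ij}$ lie in the kernel of $\partial$ in bidegree $(m,m)$. At $t=1$ and over $\QQ$, this kernel is the space of $\SL_2$-invariants, whose dimension is $\dim_kA_m$. By semicontinuity, the kernel over $\QQ(t)$ has at most this dimension. The same bound then holds for the span of the products over $\QQ(t)$, and hence for their span at $t=\zeta$.

For $i<j$, induction on $m$ gives
$$b_ja_i^m=a_i^mb_j+(t^m-1)a_i^{m-1}a_jb_i,\qquad b_j^ma_i=a_ib_j^m+(t^m-1)a_jb_ib_j^{m-1}.$$
So at $t=\zeta$ all the elements $a_i^q$ and $b_i^q$ are central. Write $d=d_{ij}$ and $c=a_jb_i$. The relations show that $d$ commutes with $c$ and $a_i$, and that $ca_i=\zeta a_ic$. Hence
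$$a_i^{m+1}b_j^{m+1}=a_i^m(d+c)b_j^m=(d+\zeta^{-m}c)\,a_i^mb_j^m,$$
which gives $a_i^qb_j^q=d^q-(-c)^q$. Since $c^q=(-1)^{q-1}a_j^qb_i^q$, we obtain
$$d_{ij}^q=a_i^qb_j^q-a_j^qb_i^q.$$
Thus $a_i\mapsto a_i^q$, $b_i\mapsto b_i^q$ restricts to a homomorphism $\psi:A_S\to B$ as in Proposition \ref{graded}.
\end{proof}

\subsection{Frobenius pullbacks}
We write $G_r$ for the kernel of $F:G\to G$.

\begin{theorem}\label{homog}
Let $Y=G/P$ be as in Proposition \ref{flag} or Proposition \ref{grass}. For each of the following varieties $X$, the category $\Qch(X)$ has an algebraic lift to $W[\zeta]$:
\begin{enumerate}
\item the homogeneous variety $G/(P\cap G_rP')$, for a standard parabolic subgroup $P'\subset P$;
\item the blow-up of $Y\times Y$ along the graph of $F$.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Proposition \ref{pullback}. For (1) we take $\zzz=(G/P')_S$. Then $Z\times_{Y,F}Y$ is the fibre product of $G/G_rP'$ and $G/P$ over $G/G_rP$. Since $P\cdot G_rP'=G_rP$, this is $G/(P\cap G_rP')$. For (2) we take the blow-up of the diagonal, as in the proof of Theorem \ref{main}.
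\end{proof}

The failure of Kodaira vanishing can persist in these lifts. Let $q=p\geq5$ and let $X=\PP(F^*\qqq)$ over $\Gr(2,p+1)$, where $\qqq$ is the tautological quotient bundle of rank two. By \cite[Theorem 3.1 and its proof]{Totaro}, $X$ is Fano and $\ooo_X(1)\otimes\omega_X^{-1}$ is ample, while $\chi(X,\ooo_X(1))<0$ and $H^i(X,\ooo_X(1))=0$ for $i\geq2$. On $\zzz=\PP(\qqq)_S$, the invertible bimodule $g^*\aaa\otimes\ooo_\zzz(1)$ lifts $\ooo_X(1)$. By flatness and semicontinuity, its $H^1$ on the generic fibre is non-zero.

\section{The ramification bound}
\subsection{The power map $\theta$}
We show that below the order $\varphi$, the $q$-th powers in a lift behave as they do in a commutative ring. Put
$$w(x,y)=\frac{(x+y)^q-x^q-y^q}{p}\in\ZZ[x,y].$$
If $p\mm=0$ and $\aaa$ is a lift of $Y$ to $\Lambda$, then multiplication by $p$ factors through a map $\ooo_Y\to\aaa$.

\begin{proposition}\label{theta}
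Suppose $p\mm=0$ and $\mm^\varphi=0$. Let $\aaa$ be a lift to $\Lambda$ of a smooth connected variety $Y$. Then $a\mapsto a^q$ factors through a map $\theta:\ooo_Y\to\aaa$, and
$$\theta(ab)=\theta(a)\theta(b),\qquad\theta(a+b)=\theta(a)+\theta(b)+p\,w(a,b).$$
\end{proposition}
\begin{proof}
The sheaf $\aaa$ is an iterated extension of copies of $\ooo_Y$, so its sections embed in the stalk $A$ at the generic point. We compute in $A$. We have $[\mm^iA,A]\subset\mm^{i+1}A$. Hence a homogeneous Lie polynomial of degree $d$ takes values in $\mm^{d-1}A$.

The restricted Lie algebra generated by $x$ and $y$ in $\FF_p\langle x,y\rangle$ is spanned by the powers $\ell^{p^j}$, where $\ell$ runs through a homogeneous basis of the free Lie algebra. It contains $(x+y)^q$. So in $\ZZ\langle x,y\rangle$ there is an identity
$$(x+y)^q=x^q+y^q+\sum_{\ell,j}c_{\ell,j}\,\ell^{p^j}+p\,\widetilde w,$$
in which $j<r$, the $c_{\ell,j}$ are integers, and $\ell$ is a Lie polynomial of degree $q/p^j$. Making $x$ and $y$ commute shows that $\widetilde w$ maps to $w$. Evaluated in $A$, the term $\ell^{p^j}$ lies in $\mm^{q-p^j}A=0$. Therefore
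$$(a+b)^q=a^q+b^q+p\,w(\bar a,\bar b),$$
where bars denote reduction modulo $\mm$. For $b\in\mm A$ the right hand side is $a^q$. This proves that $\theta$ exists, and it proves the formula for sums.

For products we may assume that $a$ and $b$ are units of $A$. The Hall--Petrescu identity \cite[III.9.4]{Huppert} reads
$$a^qb^q=(ab)^q\,c_2^{\binom q2}\cdots c_q^{\binom qq},$$
with $c_j$ in the $j$-th term of the lower central series of $A^\times$. This term is contained in $1+\mm^{j-1}A$, so $c_j=1+z$ with $z\in\mm^{j-1}A$. Let $p^s$ be the largest power of $p$ dividing $j$. Then $q/p^s$ divides $\binom qj$. Since $pz=0$, we have
$$c_j^{q/p^s}=1+z^{q/p^s}\in1+\mm^{(j-1)q/p^s}A.$$
The exponent $(j-1)q/p^s$ is at least $q$ if $s=0$, and at least $q-q/p^s\geq\varphi$ if $s\geq1$. So all the correction factors equal $1$.
\end{proof}

\subsection{The bundle $F^*\qqq$}
From now on $Y=\Gr(2,n)$ with $n\geq4$, and $\eee=F^*\qqq$. For $q=p$, the non-liftability in the next statement is known, see \cite{Zdanowicz} and the related result of \cite{DFL}. We include a short proof for all $q$.

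\begin{proposition}\label{bundle}
We have $H^1(Y,\sEnd\,\eee)=0$, and $\eee$ does not lift to a vector bundle on $\Gr(2,n)_{W_2}$.
\end{proposition}
\begin{proof}
Write $Y=U/\GL_2$, where $U$ is the set of matrices of rank two in the affine space $\mathrm{Mat}$ of $2\times n$ matrices. The complement of $U$ has codimension $n-1\geq3$, so $H^0(U,\ooo)=k[\mathrm{Mat}]$ and $H^1(U,\ooo)=0$. The bundle $\eee$ is associated with the twist $V$ by $F$ of a standard two-dimensional representation. The centre of $\GL_2$ fixes only the constants in $k[\mathrm{Mat}]$. Hence
$$H^1(Y,\sEnd\,\eee)=H^1(\GL_2,k[\mathrm{Mat}]\otimes\End V)=\Ext^1_{\GL_2}(V,V).$$
This group vanishes because $V$ is simple \cite[II.2.12]{Jantzen}.

Suppose $\eee$ lifts. Since $H^1(U,\ooo)=0$, the pullback of the lift to $U_{W_2}$ is a trivial bundle. Its sections form an equivariant free $W_2[\mathrm{Mat}]$-module, whose fibre at the origin is a representation of $\GL_2$ over $W_2$ lifting $V$. The weights of this representation under $\SL_2$ are $q$ and $-q$. Let $v$ generate the weight space of weight $q$, and put $m=q/p$. Then $f^{(m)}v=0$, as $q-2m$ is not a weight. But $e^{(m)}f^{(m)}v=\binom qmv\neq0$.
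\end{proof}

\subsection{Lifts of $X_n$}
Let $\rho:X_n=\PP(\eee)\to Y$, with $\rho_*\ooo(1)=\eee$. This is a smooth subvariety of $Y\times\PP^{n-1}$ of dimension $2n-3$, with $H^i(X_n,\ooo)=0$ for $i>0$. Its anticanonical bundle is $\ooo(2)\otimes\rho^*(\det\qqq)^{n-q}$, so it is Fano for $n>q$.

\begin{theorem}\label{bound}
Let $q$ be any power of $p$ and let $n\geq4$.
\begin{enumerate}
\item If $X_n$ has a commutative lift to $\Lambda$, then $p=0$ in $\Lambda$.
\item $\Qch(X_n)$ has an algebraic lift to $W[\zeta]$.
\item If $\Qch(X_n)$ has a flat deformation over $\Lambda$, then $p\in\mm^\varphi$.
\end{enumerate}
Hence the least ramification index of a complete discrete valuation ring of characteristic zero, with residue field $k$, to which $\Qch(X_n)$ lifts is $p^{r-1}(p-1)$.
\end{theorem}
\begin{proof}
Part (2) follows from Propositions \ref{pullback} and \ref{grass}, with $\zzz=\PP(\qqq)_S$.

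For (1) and (3), Proposition \ref{compare} allows us to start from a lift $\bbb$ of $X_n$ to $\Lambda$. Since $H^2(X_n,\ooo)=0$, the bundle $\ooo(1)$ lifts to a locally free right $\bbb$-module $\LLL$. Neither $\ooo$ nor $\ooo(1)$ has higher direct images under $\rho$. So $\aaa=\rho_*\bbb$ is a lift of $Y$, and $\rho_*\LLL$ is a locally free $\aaa$-module lifting $\eee$.

Locally free $\aaa$-modules of rank two are given by cocycles with values in $\GL_2(\aaa)$, so they have the usual obstruction theory. Across an ideal $J$ with $\mm J=0$, the obstruction lies in $J\otimes H^2(\sEnd\,\eee)$ and the lifts form a torsor under $J\otimes H^1(\sEnd\,\eee)$. By Proposition \ref{bundle}, a lift of $\eee$ to $\aaa/p\aaa$ is therefore unique up to isomorphism.

(1) Suppose $\bbb$ is commutative and $p\neq0$. Dividing by $p\mm$, we may assume $p\mm=0$, so that $\Lambda$ is a $W_2$-algebra with $p\Lambda\cong k$. Since $H^1(Y,T_Y)=0$, the lift $\aaa$ is $\Gr(2,n)_\Lambda$. Modulo $p$ the lift of $\eee$ is the constant one. The obstruction to extending it to $\Lambda$ is the image of the obstruction for $W_2$ under the isomorphism $pW_2\to p\Lambda$. It is non-zero by Proposition \ref{bundle}, a contradiction.

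(3) There is nothing to prove for $q=2$, so let $\varphi\geq2$. Suppose $p\notin\mm^\varphi$. Then $p\notin\mm^\varphi+p\mm$, so we may assume that $\mm^\varphi=p\mm=0$ and $p\Lambda\cong k$. Let $(g_{ij})$ be a cocycle for $\qqq$ on an affine covering, defined over $\FF_p$. Applying $\theta$ to all entries, we obtain matrices $\theta(g_{ij})\in\GL_2(\aaa)$ which lift a cocycle for $\eee$. By Proposition \ref{theta},
$$\theta(g_{il})=\theta(g_{ij})\theta(g_{jl})+p\,w_{ijl},$$
where $w_{ijl}$ is the matrix over $\ooo_Y$ with entries
$$(w_{ijl})_{ab}=w\big((g_{ij})_{a1}(g_{jl})_{1b},\,(g_{ij})_{a2}(g_{jl})_{2b}\big).$$
Thus $(\theta(g_{ij}))$ defines the unique lift of $\eee$ to $\aaa/p\aaa$. The obstruction to extending it to $\aaa$ is $p\otimes o$, where $o\in H^2(\sEnd\,\eee)$ is determined by the matrices $g_{ij}$ and $w_{ijl}$. In particular, $o$ depends neither on $\Lambda$ nor on $\aaa$. Since $\rho_*\LLL$ is such an extension, $o=0$.

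The same computation applies to the commutative lift $\Gr(2,n)_{W_2}$, because $\varphi\geq2$. So $\eee$ lifts to $\Gr(2,n)_{W_2}$, contrary to Proposition \ref{bundle}.
\end{proof}

\end{document}
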